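\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\renewcommand{\phi}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Ker}{\operatorname{Ker}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Outer automorphisms and finiteness properties of torsion-free Kazhdan groups acting on hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every finite group is the outer automorphism group of a torsion-free, linear, hyperbolic group with property (T), and that every countable group is the outer automorphism group of a torsion-free, residually finite, acylindrically hyperbolic group with property (T). In addition, the outer automorphism groups of finitely presented, acylindrically hyperbolic Kazhdan groups are precisely the recursively presented groups. The examples are lattices in $PSp(m,1)$ in the first case and groups of automorphisms of free products in the other two.
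\end{abstract}

\tableofcontents

\section{Introduction}

By a theorem of Paulin \cite{Pau}, $Out(G)$ is finite whenever $G$ is hyperbolic and has property (T). Chifan, Ioana, Osin, and Sun showed that there is no further restriction, and that finiteness is lost as soon as hyperbolicity is weakened to acylindrical hyperbolicity.

\begin{thm}[{\cite[Theorems 1.3 and 1.4]{CIOS}}]\label{CIOS}
Every finite group is isomorphic to $Out(G)$ for a hyperbolic Kazhdan group $G$ without non-trivial finite normal subgroups. Every countable group is isomorphic to $Out(G)$ for an acylindrically hyperbolic Kazhdan group $G$.
\end{thm}

The groups built in \cite{CIOS} contain elements of orders $2$ and $3$, whose centralizers are used to control automorphisms. They are small cancellation quotients of a hyperbolic Kazhdan group. This method gives no control over finite quotients, and it does not produce a finite presentation when $Out(G)$ is infinite.

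\begin{prob}
Can the groups $G$ in Theorem \ref{CIOS} be chosen torsion-free? Can they be chosen residually finite, or finitely presented?
\end{prob}

Our first two results show that torsion-freeness and residual finiteness can always be achieved together.

\begin{thm}\label{A}
For every finite group $Q$ and every sufficiently large prime $d$, there is a torsion-free cocompact lattice $G\le PSp(d-1,1)$ with $Out(G)\cong Q$. In particular, $Q$ is the outer automorphism group of a torsion-free, linear (hence residually finite), hyperbolic group with property (T).
\end{thm}

\begin{thm}\label{B}
Every countable group is isomorphic to $Out(G)$ for a torsion-free, residually finite, acylindrically hyperbolic group $G$ with property (T).
\end{thm}

Discrete Kazhdan groups are finitely generated. Finite presentability, on the other hand, does restrict $Out(G)$, and we determine the restriction exactly. A countable group is \emph{recursively presented} if it has a presentation with generators $q_1,q_2,\ldots$ and a recursively enumerable set of relators.

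\begin{thm}\label{C}
For a countable group $Q$, the following conditions are equivalent.
\begin{enumerate}
\item[(a)] $Q$ is recursively presented.
\item[(b)] $Q\cong Out(G)$ for a finitely presented, torsion-free, acylindrically hyperbolic group $G$ with property (T).
\item[(c)] $Q\cong Out(G)$ for a finitely presented group $G$.
\end{enumerate}
\end{thm}

Theorem \ref{A} realizes every finite group as the isometry group of a closed quaternionic hyperbolic manifold. The analogous statement was proved by Belolipetsky and Lubotzky \cite{BL} for real hyperbolic manifolds of any given dimension at least $2$ (see \cite{BC} for arithmetic examples), and by Lubotzky and Stover \cite{LSt} for holomorphic isometries of complex hyperbolic surfaces. From \cite{BL} we borrow the idea of computing normalizers inside a maximal lattice. The rest of that argument needs a finite index subgroup mapping onto a non-abelian free group, which property (T) forbids. We use congruence quotients instead and let the dimension depend on $Q$.

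Theorem \ref{CIOS} was preceded by the work of Ollivier--Wise \cite{OW}, Belegradek--Osin \cite{BO}, and Minasyan \cite{Min}. Cornulier \cite{Cor} constructed finitely presented Kazhdan groups with infinite outer automorphism group. Without property (T), Bumagin and Wise \cite{BW} realized every finitely presented group as $Out(G)$ with $G$ finitely generated and residually finite, and asked whether the same can be done for every countable group \cite[Problem 1]{BW}. Partial results were obtained by Logan \cite{Log1,Log2}. Theorem \ref{B} says that the answer is positive even within the class of acylindrically hyperbolic Kazhdan groups.

Theorems \ref{B} and \ref{C} rest on the following general result, which adds property (T) and acylindrical hyperbolicity to a group without changing its outer automorphisms. We denote by $\rk(\Gamma)$ the supremum of the ranks of free abelian subgroups of $\Gamma$, and consider the following condition.

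\medskip
\noindent($\ast$)\quad \emph{$\Gamma$ is non-trivial, finitely generated, torsion-free, freely indecomposable, has trivial center, and $\rk(\Gamma)<\infty$.}

\begin{thm}\label{main}
If $\Gamma$ satisfies ($\ast$), then there is a torsion-free, acylindrically hyperbolic group $G$ with property (T) such that $Out(G)\cong Out(\Gamma)$. If $\Gamma$ is residually finite, then so is $G$. If $\Gamma$ is finitely presented, then so is $G$.
\end{thm}

The group $G$ is a finite index subgroup of the kernel of $Aut(\Gamma\ast F_n)\to Out(\Gamma)$ for large $n$. Property (T) is deduced from the Kazhdan constants of Kaluba, Kielak, and Nowak \cite{KKN}. The central step is to prove that the inner automorphisms of $\Gamma\ast F_n$ form a characteristic subgroup of $G$. We recognize them by means of large direct products, an idea used by Bridson and Wade \cite{BWa} for $Aut(F_n)$.

\begin{rem}
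We do not know whether residual finiteness can be added to Theorem \ref{C} (b). By Theorem \ref{main}, it would suffice to realize $Q$ by a finitely presented, residually finite group satisfying ($\ast$). Also, unlike \cite[Theorem 4.5]{CIOS}, our construction does not make $G$ a quotient of a prescribed hyperbolic group.
\end{rem}

Section 2 collects the results we quote. Theorem \ref{main} is proved in Section 3, and Theorems \ref{A}--\ref{C} are proved in Section 4.

\section{Preliminaries}

\subsection{Acylindrical hyperbolicity and property (T)}

A group is \emph{acylindrically hyperbolic} if it has a non-elementary acylindrical action on a hyperbolic space. This property passes to infinite normal subgroups \cite[Lemma 7.1]{Osi} and to subgroups of finite index.

\begin{thm}[Genevois--Horbez, \cite{GH}]\label{GH}
The automorphism group of a finitely generated group with infinitely many ends is acylindrically hyperbolic.
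\end{thm}

For property (T), we refer to \cite{BHV}. It is invariant under passing to finite index subgroups and overgroups, it holds for lattices in $PSp(m,1)$ with $m\ge2$, and it forces every action on a tree to have a fixed point.

Let $F_n$ be the free group with basis $x_1,\ldots,x_n$. Let $S_n$ be the set of Nielsen transformations $x_i\mapsto x_ix_j^{\pm1}$ and $x_i\mapsto x_j^{\pm1}x_i$, where $i\ne j$. Here and below, generators that are not mentioned are fixed. The set $S_n$ generates a subgroup $SAut(F_n)$ of index $2$ in $Aut(F_n)$. Its Kazhdan constant is bounded below by a constant multiple of $n^{-1/2}$, which can be stated as follows.

\begin{thm}[Kaluba--Kielak--Nowak, \cite{KKN}]\label{KKN}
There is a constant $C$ such that, for all sufficiently large $n$ and every vector $\xi$ in a unitary representation of $SAut(F_n)$, we have
$$\|\xi-\Pi\xi\|^2\le Cn\max_{s\in S_n}\|s\xi-\xi\|^2,$$
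where $\Pi$ is the orthogonal projection onto the invariant vectors.
\end{thm}

\subsection{Small cancellation groups}

Let $H$ be given by a finite $C'(1/6)$ presentation in which no relator is a proper power. Then $H$ is torsion-free, hyperbolic, and has cohomological dimension $\cd(H)\le2$. In particular, centralizers of its non-trivial elements are cyclic. By Greendlinger's lemma, every non-empty reduced word representing $1$ contains more than half of a cyclic shift of a relator or of its inverse (see \cite[Chapter V]{LS}). Two elements are \emph{commensurable} if they have conjugate non-zero powers.

The group $H$ is virtually special by the work of Wise \cite{Wis04} and Agol \cite{Ago}. This gives part (a) below. Part (b) is then a case of Wise's omnipotence theorem \cite[Theorem 14.26]{Wis21}, and part (c) is a case of a theorem of Antol\'{\i}n, Minasyan, and Sisto \cite[Theorem 7.1]{AMS}.

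\begin{thm}\label{SC}
For $H$ as above, the following hold.
\begin{enumerate}
\item[(a)] $H$ is residually finite.
\item[(b)] Let $h_1,h_2\in H\setminus\{1\}$ be non-commensurable. There is $K\ge1$ such that, for any positive integers $e_1,e_2$, the images of $h_1,h_2$ in some finite quotient of $H$ have orders $Ke_1,Ke_2$.
\item[(c)] Let $S\le H$ be non-cyclic and let $\phi\colon S\to H$ be a homomorphism such that $\phi(s)$ is commensurable with $s$ for all $s\ne1$. Then $\phi$ is conjugation by an element of $H$.
\end{enumerate}
\end{thm}

\subsection{Free products and amalgams}\label{Sec:FP}

Let $\Gamma$ satisfy ($\ast$), let $n\ge3$, and let $P=\Gamma\ast F_n$. The subgroup $\Gamma$ is malnormal and has trivial centralizer in $P$. We identify $P$ with $Inn(P)$, so that $\alpha g\alpha^{-1}=\alpha(g)$ for $\alpha\in Aut(P)$ and $g\in P$. We also regard $Aut(\Gamma)$ and $Aut(F_n)$ as subgroups of $Aut(P)$.

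By Kurosh's theorem, every automorphism of $P$ sends $\Gamma$ to a conjugate. The actions on $\Gamma$ and on the quotient of $P$ by the normal closure of $\Gamma$ define an epimorphism
$$\Theta=(\Theta_1,\Theta_2)\colon Aut(P)\to Out(\Gamma)\times Out(F_n).$$
Let $E$ be the group of automorphisms fixing $\Gamma$ pointwise; equivalently, $E$ is the centralizer of $\Gamma$ in $Aut(P)$. We put
$$N=\Ker\Theta_1=P\rtimes E.$$
For $\gamma\in\Gamma$, define elements of $E$ by
$$\rho_{i,\gamma}\colon x_i\mapsto x_i\gamma\qquad{\rm and}\qquad\lambda_{i,\gamma}\colon x_i\mapsto\gamma^{-1}x_i.$$
They generate a subgroup $T\cong\Gamma^{2n}$ of $\Ker\Theta$.

\begin{lem}\label{gen}
If $Y$ generates $\Gamma$, then $N$ is generated by $Aut(F_n)$ and the elements $x_i$ and $\rho_{i,y}$, where $1\le i\le n$ and $y\in Y$.
\end{lem}

\begin{proof}
Let $N_0\le N$ be the subgroup they generate. It contains $T$, since inverting $x_i$ conjugates $\rho_{i,\gamma}$ to $\lambda_{i,\gamma}$. It contains $P$, since $y=x_1^{-1}\rho_{1,y}(x_1)$. Hence it is normalized by $Aut(\Gamma)$.

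By the theorem of Fouxe-Rabinovitch \cite{FR}, $Aut(P)$ is generated by $Aut(\Gamma)$, $Aut(F_n)$, $T$, and the automorphisms that conjugate $\Gamma$ by some $x_i$ and fix $F_n$. The latter belong to $P\cdot Aut(F_n)$. Thus $Aut(P)=N_0Aut(\Gamma)$ and $N=N_0Inn(\Gamma)$. The automorphism conjugating $\Gamma$ by $\gamma$ and fixing $F_n$ equals $\gamma\prod_i\lambda_{i,\gamma}\rho_{i,\gamma}\in N_0$. Therefore, $N=N_0$.
\end{proof}

We will use the spine of the outer space of $P$.

\begin{thm}[Guirardel--Levitt, {\cite[Sections 4 and 5]{GL}}]\label{GL}
The group $Out(P)$ acts cocompactly on a contractible simplicial complex $\mathcal S$ with the following properties.
\begin{enumerate}
\item[(a)] Vertices of $\mathcal S$ are marked finite graphs of groups with fundamental group $P$ and trivial edge groups. In each of them, one \emph{special} vertex carries a conjugate of $\Gamma$, and all other vertices have trivial groups and valence at least $3$. Simplices are chains of such graphs, each obtained from the previous one by collapsing a non-trivial forest.
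\item[(b)] If the special vertex has valence $v$, then the elements of $Out(P)$ that stabilize the marked graph and act trivially on the underlying graph form the group $\Gamma^{v-1}\rtimes Aut(\Gamma)$. Here $Aut(\Gamma)$ acts diagonally, and $\Theta_1$ induces the natural map to $Out(\Gamma)$.
\end{enumerate}
\end{thm}

Finally, we record a consequence of Levitt's characterization of rigid trees.

\begin{lem}\label{Lev}
Let $A=A_1\ast_KA_2$ be finitely generated, with $K\ne A_1,A_2$. If $\phi\in Aut(A)$ sends each $A_i$ to a conjugate of itself, then there is $g\in A$ such that $\phi(A_i)=gA_ig^{-1}$ for both $i=1,2$.
\end{lem}

\begin{proof}
The Bass--Serre tree is reduced, and any two of its edges with a common origin lie in the same orbit. By \cite[Theorem 1]{Lev}, such a tree is invariant under all automorphisms preserving the set of elliptic subgroups. Hence the vertices fixed by $\phi(A_1)$ and $\phi(A_2)$ are adjacent.
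\end{proof}

\section{Kazhdan groups of automorphisms of free products}

Throughout this section, we keep the notation of Section \ref{Sec:FP}.

\subsection{Property (T)}

As in \cite{KKN}, we compare a Laplacian with its square. It will be enough to do this on $SAut(F_n)$-invariant vectors.

\begin{lem}\label{T}
For all sufficiently large $n$, the group $N$ has property (T).
\end{lem}

\begin{proof}
Let $y_1,\ldots,y_{k-1}$ generate $\Gamma$ and let $A=SAut(F_n)$. Put $u_{i,l}=\rho_{i,y_l}$ for $l<k$, and $u_{i,k}=x_i$. These elements have the following properties.
\begin{enumerate}
\item[(i)] For fixed $l$, all elements $u_{i,l}$ and $u_{j,l}u_{i,l}$ with $i\ne j$ are conjugate under $A$.
\item[(ii)] If $i\ne j$ and $l\ne m$, then $u_{i,l}$ commutes with $u_{j,m}$.
\item[(iii)] An element $s\in S_n$ commutes with $u_{i,l}$ unless $i$ is one of the two indices involved in $s$.
\end{enumerate}
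Only the claim about products in (i) needs an explanation. For $l=k$, it holds because $x_jx_i$ is the image of $x_i$ under a Nielsen transformation. For $l<k$, the product fixes $x_jx_i^{-1}$, so it is given by the same formula as $u_{i,l}$ once $x_j$ is replaced with $x_jx_i^{-1}$ in the basis.

Let $M=\langle A,u_{1,1},\ldots,u_{1,k}\rangle$; it contains all $u_{i,l}$. The inversion of $x_n$ normalizes $M$, so $|N:M|\le2$ by Lemma \ref{gen}. Thus it suffices to prove that $M$ has property (T).

Consider a unitary representation of $M$, and let $\Pi$ be the projection onto the space $V$ of $A$-invariant vectors. Put
$$\Delta_{i,l}=2-u_{i,l}-u_{i,l}^{-1}\qquad{\rm and}\qquad\Delta=\sum_{i,l}\Delta_{i,l}.$$
Fix $v\in V$. Elements conjugate under $A$ move $v$ by the same distance. Hence $\e_l=\|u_{i,l}v-v\|^2$ does not depend on $i$. For $\e=\sum_l\e_l$, we have
\begin{equation}\label{e1}
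\langle\Delta v,v\rangle=n\e\qquad{\rm and}\qquad\sum_l\|\Delta_{i,l}v\|\le2\sum_l\sqrt{\e_l}\le2\sqrt{k\e}.
\end{equation}

For fixed $l$, let $p_i=v-u_{i,l}v$ and $q_i=v-u_{i,l}^{-1}v$. By (i), we have $\|p_i\|^2=\|q_j\|^2=\|p_i-q_j\|^2=\e_l$ for $i\ne j$, and so ${\rm Re}\,\langle p_i,q_j\rangle=\e_l/2$. Also ${\rm Re}\,\langle p_i,q_i\rangle\ge-\e_l$. Since $\Delta_{i,l}v=p_i+q_i$, we obtain
$$\Big\|\sum_i\Delta_{i,l}v\Big\|^2\ge4\,{\rm Re}\,\Big\langle\sum_ip_i,\sum_jq_j\Big\rangle\ge2n(n-3)\e_l.$$
Now consider the products $\langle\Delta_{i,l}v,\Delta_{j,m}v\rangle$ with $l\ne m$. Those with $i\ne j$ are non-negative, because the two operators are positive and commute by (ii). The absolute values of those with $i=j$ add up to at most $4kn\e$ by (\ref{e1}). Therefore,
$$\|\Delta v\|^2\ge(2n-6-4k)n\e.$$

By (iii) and (\ref{e1}), we have $\|s\Delta v-\Delta v\|\le8\sqrt{k\e}$ for all $s\in S_n$. Theorem \ref{KKN} gives $\|\Delta v-\Pi\Delta v\|^2\le64Ckn\e$. Thus, for large $n$,
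$$\|\Pi\Delta v\|^2\ge(2n-6-4k-64Ck)n\e\ge\langle\Delta v,v\rangle.$$
It follows that the spectrum of the positive operator $\Pi\Delta|_V$ is contained in $\{0\}\cup[1,\infty)$.

Suppose that the representation has almost invariant unit vectors. By Theorem \ref{KKN}, they can be chosen in $V$. Then $0$ belongs to the spectrum of $\Pi\Delta|_V$ and, being isolated, is an eigenvalue. A corresponding eigenvector has $\e=0$ and is therefore fixed by $M$.
\end{proof}

\subsection{A self-normalizing subgroup of $Out(F_n)$}

The group $N$ has torsion, and passing to an arbitrary finite index subgroup may create new outer automorphisms. The next lemma lets us avoid both problems.

\begin{lem}\label{SN}
Let $n\equiv1\pmod3$ be a prime. Then $Out(F_n)$ has a self-normalizing subgroup $B$ of finite index whose image in $GL_n(\ZZ)$ is torsion-free.
\end{lem}

\begin{proof}
We choose self-normalizing subgroups in three finite quotients of $Out(F_n)$. The first quotient is $GL_n(\FF_2)$, in which we take the Borel subgroup $B_2$. It is a $2$-group.

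The second quotient is $SL_n(\FF_5)$. It is obtained from $GL_n(\ZZ)$ by reducing $\det(g)g$ modulo $5$, which makes sense as $n$ is odd. Let $Z\le SL_n(\FF_5)$ be the group of multiplications by elements of norm $1$ in $\FF_{5^n}$. Its order $(5^n-1)/4$ is odd and congruent to $1$ modulo $n$. Since $Z$ generates the field, its normalizer in $SL_n(\FF_5)$ is $B_5=Z\rtimes Gal(\FF_{5^n}/\FF_5)$, a group of odd order. Being a normal Hall subgroup, $Z$ is characteristic in $B_5$. Hence $B_5$ is self-normalizing.

The third quotient comes from the determinant of the Magnus representation (compare \cite{Mor}). For $\alpha\in Aut(F_n)$, let $J(\alpha)$ be the matrix of Fox derivatives $\partial\alpha(x_i)/\partial x_j$, with entries projected to $\ZZ[F_n^{ab}]$. The chain rule reads $J(\alpha\beta)=\alpha(J(\beta))J(\alpha)$. So $\det J(\alpha)$ is a unit, hence equals $\pm c(\alpha)$ with $c(\alpha)\in F_n^{ab}$, and $c$ is a crossed homomorphism. We obtain a homomorphism $Aut(F_n)\to\ZZ^n\rtimes GL_n(\ZZ)$. It is onto, because $x_j\mapsto x_ix_jx_i^{-1}$ goes to the translation by $x_i$. Conjugation by $x_i$ goes to the translation by $x_i^{n-1}$. Since $3$ divides $n-1$, reduction modulo $3$ maps $Out(F_n)$ onto the affine group $AGL_n(\FF_3)$.

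As $3$ divides $n+2$, the group $B_3=Sym(n+2)$ acts on the $n$-dimensional affine space
$$\Big\{v\in\FF_3^{n+2}\;\Big|\;\sum v_i=1\Big\}\Big/\langle(1,\ldots,1)\rangle.$$
The linear part of this action is the fully deleted permutation module, which is faithful and absolutely irreducible. Since $B_3$ has trivial center, none of its elements has linear part $-1$. There is no fixed point, since a vector whose class is fixed by all transpositions is constant and thus has zero sum. An element of $AGL_n(\FF_3)$ centralizing $B_3$ has linear part $\pm1$. If this part were $-1$, its unique fixed point would be fixed by $B_3$. So it is a translation by an invariant vector, and is trivial. As all automorphisms of $Sym(n+2)$ are inner, $B_3$ is self-normalizing in $AGL_n(\FF_3)$.

No two of the three quotients share a composition factor. Hence $Out(F_n)$ maps onto their product, and the preimage $B$ of $B_2\times B_3\times B_5$ is self-normalizing. Suppose that the image $g\in GL_n(\ZZ)$ of an element of $B$ has prime order. If the order is odd, then $g\equiv1\pmod2$ by the choice of $B_2$. This is impossible, as the congruence subgroup of level $2$ is residually a finite $2$-group. If the order is $2$, then $g\equiv\pm1\pmod5$ by the choice of $B_5$, and so $g=-1$ by Minkowski's lemma. This contradicts the choice of $B_3$.
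\end{proof}

\subsection{Rigidity}

Let $r=\rk(\Gamma)\ge1$. We fix a prime $n\equiv1\pmod3$ such that $n\ge r+2$ and Lemma \ref{T} applies. With $B$ as in Lemma \ref{SN}, put
$$G=\Theta^{-1}(\{1\}\times B)=P\rtimes D,\qquad{\rm where}\quad D=G\cap E=C_G(\Gamma).$$
Note that $G$ has finite index in $N$ and $T\le D$.

\begin{lem}\label{rank}
The group $D$ is torsion-free and $\rk(D)\le2nr$. If $\Gamma$ is finitely presented, then so is $D$.
\end{lem}

\begin{proof}
We let $D\cong G/P\le Out(P)$ act on the complex $\mathcal S$ from Theorem \ref{GL}. Let $\sigma$ be a simplex and let $X$ be the largest graph in the corresponding chain. Suppose that the special vertex of $X$ has valence $v$ and that there are $w$ other vertices. Then $X$ has $w+n$ edges, so $2(w+n)\ge v+3w$. Every collapse decreases the number of vertices. Hence
$$\dim\sigma\le w\le2n-v.$$

An element of the stabilizer $D_\sigma$ induces an automorphism of the finite graph $X$. Its action on $H_1(X)=F_n^{ab}$ has finite order and is therefore trivial by the choice of $B$. A finite connected graph of rank at least $2$ without vertices of valence $1$ has no non-trivial automorphisms acting trivially on homology. The graph $X$ is obtained from such a graph by attaching at most one edge, so $D_\sigma$ acts trivially on $X$. Conversely, an outer automorphism that stabilizes the marked graph and acts trivially on $X$ fixes $\sigma$ and has trivial image in $Out(F_n)$. By Theorem \ref{GL} (b),
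$$D_\sigma\cong\Gamma^{v-1}\rtimes Inn(\Gamma)\cong\Gamma^v.$$

Let $Z\le D$ be a finitely generated abelian subgroup. Then $Z_\sigma$ is free abelian of rank at most $vr$, and so
$$\dim\sigma+\cd(Z_\sigma)\le2n+v(r-1)\le2nr.$$
Since $\mathcal S$ is contractible, this implies $\cd(Z)\le2nr$ (see \cite[VIII.2, Exercise 4]{Bro}). The first two claims follow. The last one holds because a group acting cocompactly on a simply connected complex with finitely presented stabilizers is finitely presented \cite{Bro84}.
\end{proof}

\begin{prop}\label{char}
The subgroup $P$ is characteristic in $G$.
\end{prop}

\begin{proof}
Let $\phi\in Aut(G)$ and $L=\phi(P)$. Then $L\lhd G$ and $G/L\cong D$. By Kurosh's theorem, $\rk(L)=\rk(P)=r$. It suffices to show that $P\le L$, since the same argument applies to $\phi^{-1}$. We fix $m\ge1$ such that all automorphisms $x_j\mapsto x_jx_i^m$ with $i\ne j$ belong to $D$, and we write $\sigma_j$ for $x_j\mapsto x_jx_1^m$.

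\smallskip
\emph{Step 1: $L\cap(\Gamma\times T)\le\Gamma$.} Suppose that an element of this intersection has a non-trivial coordinate in one of the $2n$ factors of $T$. Since $\Gamma$ has trivial center, its commutator with a suitable element of that factor is a non-trivial element $\tau\in L$ of that factor. For definiteness, let $\tau=\rho_{1,\gamma}$ or $\tau=\lambda_{1,\gamma}$ with $\gamma\ne1$. For $j\ge2$, the commutator $\tau\sigma_j\tau^{-1}\sigma_j^{-1}\in L$ is the automorphism
$$x_j\mapsto x_jw,\qquad{\rm where}\quad w=\tau(x_1)^mx_1^{-m}\in(\Gamma\ast\langle x_1\rangle)\setminus\{1\}.$$
These commutators generate a copy of $\ZZ^{n-1}$ in $L$. This contradicts $n-1>r$.

\smallskip
\emph{Step 2: $\Gamma\le L$.} By Step 1, the group $G/L\cong D$ contains $(\Gamma/(\Gamma\cap L))\times T$. If the first factor is non-trivial, then it contains $\ZZ$, because $D$ is torsion-free. This gives $\rk(D)\ge2nr+1$, contrary to Lemma \ref{rank}.

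\smallskip
\emph{Step 3: we can assume that $\phi(\Gamma)=\Gamma$.} Step 2 applies to every automorphism of $G$. Hence every automorphism of $G$ maps $\Gamma$ into $P$ and, by Kurosh's theorem, into a $P$-conjugate of $\Gamma$. Composing $\phi$ with an inner automorphism does not change $L$, so we can assume that $\phi(\Gamma)\le\Gamma$. Then $\phi^{-1}(\Gamma)$ contains $\Gamma$ and lies in a conjugate of $\Gamma$. By malnormality, it equals $\Gamma$.

\smallskip
\emph{Step 4: $x_i\in L$ for all $i$.} We give the argument for $i=1$. By Step 3, $\phi$ preserves $D=C_G(\Gamma)$, and so $G=L\rtimes D$. Choose $\delta\in D$ with $x_1\delta\in L$. We will show that $\delta=1$.

If $g\in P$ and $\alpha\in D$ centralizes $g\Gamma g^{-1}$, then $g^{-1}\alpha(g)\in C_P(\Gamma)=\{1\}$, that is, $\alpha$ commutes with $g$. Applying $\phi$, we see that the same implication holds for all $g\in L$. For $g=x_1\delta$, we have $g\Gamma g^{-1}=x_1\Gamma x_1^{-1}$. Therefore, every $\alpha\in D$ fixing $x_1$ commutes with $x_1\delta$, and hence with $\delta$.

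Let $j\ge2$. Since $\delta$ commutes with $\rho_{j,\gamma}$, the element $a_j=\delta(x_j)x_j^{-1}$ is fixed by $\rho_{j,\gamma}$ for all $\gamma\in\Gamma$. Write it in the reduced form
$$a_j=g_0x_j^{e_1}g_1\cdots x_j^{e_s}g_s,$$
where $e_t=\pm1$ and the elements $g_t$ do not involve $x_j$. The automorphism $\rho_{j,\gamma}$ multiplies $g_t$ by $\gamma$ on the left if $e_t=1$, and by $\gamma^{-1}$ on the right if $e_{t+1}=-1$. The form stays reduced, so every $g_t$ must remain unchanged. This rules out multiplication on one side only. It also rules out multiplication on both sides, since in that case $g_t\ne1$ would centralize $\Gamma$. Hence $s=0$.

Now the equality $\delta\lambda_{j,\gamma}(x_j)=\lambda_{j,\gamma}\delta(x_j)$ reads $\gamma^{-1}a_jx_j=a_j\gamma^{-1}x_j$. Thus $a_j=1$, and $\delta$ fixes $x_2,\ldots,x_n$. Finally, $\delta\sigma_2(x_2)=\sigma_2\delta(x_2)$ gives $\delta(x_1)^m=x_1^m$. Since $C_P(x_1^m)=\langle x_1\rangle$, we get $\delta(x_1)=x_1$ and $\delta=1$.

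\smallskip
Steps 2 and 4 together show that $P\le L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The group $N$ is an infinite normal subgroup of $Aut(P)$, so it is acylindrically hyperbolic by Theorem \ref{GH}. It has property (T) by Lemma \ref{T}. Both properties pass to $G$. By Lemma \ref{rank}, $G=P\rtimes D$ is torsion-free, and it is finitely presented if $\Gamma$ is. If $\Gamma$ is residually finite, then so is $P$, and hence so is $Aut(P)$ by Baumslag's theorem \cite{Bau}.

By Proposition \ref{char}, every $\phi\in Aut(G)$ restricts to some $\alpha\in Aut(P)$. Applying $\phi$ to the identity $gpg^{-1}=g(p)$, where $g\in G$ and $p\in P$, we obtain $\phi(g)=\alpha g\alpha^{-1}$. Since $P$ has trivial centralizer in $Aut(P)$, this identifies $Aut(G)$ with the normalizer of $G$ in $Aut(P)$. As $B$ is self-normalizing, this normalizer is $\Theta^{-1}(Out(\Gamma)\times B)$. Hence $Out(G)\cong Out(\Gamma)$.
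\end{proof}

\section{Kazhdan groups with prescribed outer automorphisms}

\subsection{Quaternionic lattices}

We begin with two lemmas on finite groups. Every finite group is a normalizer quotient of a symmetric group by a theorem of Entin and Tsang \cite{ET}. We include a short proof of the version we need.

\begin{lem}\label{perm}
For every finite group $Q$ and every sufficiently large prime $d$, there is a subgroup $R\le Sym(d)$ of order prime to $d$ such that $N_{Sym(d)}(R)/R\cong Q$.
\end{lem}

\begin{proof}
By Frucht's theorem, $Q$ is the automorphism group of a non-empty finite simple graph. Let $\Omega$ be the disjoint union of a three-element set $\Omega_v$ for each vertex $v$, the set $\Omega_v\times\Omega_w$ for each edge $\{v,w\}$, and a set $\Omega_0$ with $|\Omega_0|\ge10$ chosen so that $|\Omega|=d$. These sets are the orbits of
$$R=Sym(\Omega_0)\times\prod_vSym(\Omega_v),$$
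a group of order prime to $d$.

The normalizer of $R$ permutes the orbits of size $3$, and so it acts on the vertices. Distinct vertices $v,w$ are adjacent if and only if some orbit maps $R$-equivariantly onto both $\Omega_v$ and $\Omega_w$. We thus get a homomorphism from the normalizer to $Q$. It is onto because the construction is natural. An element of its kernel, after multiplication by an element of $R$, fixes $\Omega_0$ and all $\Omega_v$ pointwise. It then centralizes $R$, since $R$ acts faithfully on the union of these sets. Distinct points of $\Omega$ have distinct stabilizers in $R$, so this element is trivial.
\end{proof}

\begin{lem}\label{Sp}
Let $Q$, $d$, $R$ be as in Lemma \ref{perm}, and let $p,q>d$ be primes with $p\equiv-1\pmod d$.
\begin{enumerate}
\item[(a)] $PSp_{2d}(\FF_p)$ has a self-normalizing subgroup $B_p$ of order $dp^d(p^d-1)/2$.
\item[(b)] $PSp_{2d}(\FF_q)$ has a subgroup $B_q$ of order $|R|q^d(q^2-1)^d/2$ whose normalizer $N(B_q)$ satisfies $N(B_q)/B_q\cong Q$.
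\end{enumerate}
\end{lem}

\begin{proof}
In both cases, we construct a subgroup of $Sp_{2d}$ containing $-1$ and take its image.

(a) Let $\FF=\FF_{p^d}$. Equip $\FF^2=V_+\oplus V_-$ with the symplectic form ${\rm Tr}_{\FF/\FF_p}\circ\det$, where $V_\pm$ are the coordinate lines. Let $U$ and $Z$ be the upper unitriangular and the diagonal subgroups of $SL_2(\FF)$, and consider the group $UZ\rtimes Gal(\FF/\FF_p)$. Its subgroups $U$ and $UZ$ are normal Hall subgroups, hence characteristic.

Let $g\in Sp_{2d}(\FF_p)$ normalize this group. By the Schur--Zassenhaus theorem, after multiplying $g$ by an element of $U$ we can assume that it normalizes $Z$. It preserves the space $V_+$ of $U$-fixed vectors. The irreducible $\FF_pZ$-modules $V_\pm$ are not isomorphic, because inversion on $\FF^\times$ is not induced by a field automorphism. So $g$ preserves $V_-$ as well. On $V_+$, it normalizes $\FF^\times$ and is therefore semilinear. Multiplying by an element of $Z\rtimes Gal(\FF/\FF_p)$, we make $g$ trivial on $V_+$. The form pairs $V_+$ and $V_-$ perfectly, so now $g=1$.

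(b) Decompose $\FF_q^{2d}$ into $d$ orthogonal symplectic planes and consider $SL_2(\FF_q)^d\rtimes R$. The subgroup $SL_2(\FF_q)^d$ is generated by all elements of order $q$, so it is characteristic. Its normalizer permutes the planes, which are pairwise non-isomorphic irreducible modules, and hence equals $SL_2(\FF_q)^d\rtimes Sym(d)$. It remains to apply Lemma \ref{perm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $d>17$ be a prime as in Lemma \ref{perm}, let $m=d-1$, and let $k=\QQ(\sqrt2)$. Let $\mathbf G$ be the unitary group of the form
$$\bar z_1z_1+\cdots+\bar z_mz_m-\sqrt2\,\bar z_0z_0$$
over the Hamilton quaternions with coefficients in $k$. It is a $k$-form of $Sp_{2d}$, with groups of real points $Sp(m,1)$ and $Sp(m+1)$. The image of $\mathbf G(\ZZ[\sqrt2])$ is a cocompact lattice in $PSp(m,1)$. Since covolumes of lattices are bounded away from zero, it lies in a maximal lattice $\Lambda$ (see \cite[Chapter XI]{Rag}).

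By Borel's theorem \cite{Bor}, the commensurator of $\Lambda$ in $PSp(m,1)$ is the group $\overline{\mathbf G}(k)$ of $k$-points of the adjoint group. Its elements are represented by similitudes of the form. Comparing signatures shows that their multipliers are totally positive. Adjoin to $k$ the square roots of the multipliers of a finite generating set of $\Lambda$ and of their Galois conjugates. We obtain a totally real Galois extension $k'/\QQ$ whose Galois group has exponent dividing $4$.

Let $p$ be a sufficiently large prime that splits completely in $k'$. An embedding $k'\to\QQ_p$ gives an embedding $\overline{\mathbf G}(k)\le PGSp_{2d}(\QQ_p)$. Rescaling the generators by the square roots of their multipliers shows that
$$\Lambda\le K_p:=Sp_{2d}(\ZZ_p)/\{\pm1\}.$$
We denote by $K_p^1$ the kernel of $K_p\to PSp_{2d}(\FF_p)$. It is a pro-$p$ group normalized by $PGSp_{2d}(\ZZ_p)$. By strong approximation \cite[Theorem 7.12]{PR}, $\Lambda$ is dense in $K_p\times K_q$ for any two distinct such primes $p,q$.

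Let $M$ be a common multiple of $4d$ and the orders of the torsion elements of $\Lambda$. We use Chebotarev's theorem to choose large primes $p,q>M$ that split completely in $k'$ and satisfy
$$p\equiv-1\pmod M\qquad{\rm and}\qquad q\equiv16\pmod d.$$
For $p$, apply it to complex conjugation on $k'(\zeta_M)$. For $q$, apply it to the fourth power of an automorphism of $k'(\zeta_d)$ sending $\zeta_d$ to $\zeta_d^2$. Consider the epimorphism
$$\pi\colon\Lambda\to PSp_{2d}(\FF_p)\times PSp_{2d}(\FF_q),$$
and let $G=\pi^{-1}(B_p\times B_q)$, where $B_p$ and $B_q$ are given by Lemma \ref{Sp}.

Suppose that $G$ has an element of prime order $\ell$. Then $\ell$ divides $M$. The element belongs to neither $K_p^1$ nor $K_q^1$, so $\ell$ divides both $|B_p|$ and $|B_q|$. Since $(p^d-1)/2\equiv-1\pmod{M/2}$, the first condition forces $\ell=d$. But $d$ does not divide $|B_q|$, because $q\not\equiv0,\pm1\pmod d$. Thus $G$ is torsion-free.

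Let $g\in PSp(m,1)$ normalize $G$. Then $g\in\overline{\mathbf G}(k)$, and $g$ normalizes the closure of $G$ in $K_p$, which is the full preimage $\widetilde B_p$ of $B_p$. We claim that $g\in PGSp_{2d}(\ZZ_p)$. Otherwise, take a Cartan decomposition $g=c_1tc_2$, where $c_1,c_2\in PGSp_{2d}(\ZZ_p)$ and $t$ is diagonal. The roots $\alpha$ with $\alpha(t)\notin\ZZ_p$ are the roots of the unipotent radical of a proper parabolic subgroup, so there are at least $2d-1$ of them. For each of them, the group
$$tK_p^1t^{-1}=c_1^{-1}gK_p^1g^{-1}c_1\le c_1^{-1}\widetilde B_pc_1$$
contains the $\ZZ_p$-points of the corresponding root subgroup. Hence $p^{2d-1}$ divides $|B_p|$, which is false. The claim is proved, and the same argument works for $q$.

Consequently, $g$ normalizes $\Ker\pi=G\cap K_p^1\cap K_q^1$. The normalizer of the lattice $\Ker\pi$ is a lattice containing $\Lambda$, so $g\in\Lambda$ by maximality. Now Mostow rigidity \cite{Mos} and Lemma \ref{Sp} give
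$$Out(G)\cong N_{PSp(m,1)}(G)/G=N_\Lambda(G)/G\cong Q.$$
Being a cocompact lattice in $PSp(m,1)$, the group $G$ is linear, hyperbolic, and has property (T).
\end{proof}

\subsection{Auxiliary groups}

We now construct the groups to which Theorem \ref{main} will be applied. Both constructions start from that of Rips \cite{Rip}, which was used to prescribe outer automorphisms in \cite{BW,CIOS}. Let $F$ be the free group with basis $a,b$. A \emph{syllable} of a word is a maximal subword that is a power of one letter. Relators are regarded as cyclic words.

\begin{defn}
A finite presentation $\langle a,b,X\mid\mathcal R\rangle$ is \emph{admissible} if every piece has at most five syllables, and every $R\in\mathcal R$ is cyclically reduced, is not a proper power, has at most three occurrences of letters from $X^{\pm1}$, and has only syllables of length less than $\|R\|/100$.
\end{defn}

Admissible presentations satisfy $C'(1/20)$, so Theorem \ref{SC} applies to them. A subword covering more than half of a relator has more than $50$ syllables, and hence involves both $a$ and $b$. By Greendlinger's lemma, $[a,b]\ne1$. It follows that only the identity commutes with both $a$ and $b$.

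\begin{lem}\label{add}
Let $H$ be given by an admissible presentation, let $U$ be a word of length at most $3$, and let $\mathcal C$ be a coset of a finite index normal subgroup of $F$. There is $W\in\mathcal C$ such that adding the cyclic reduction of $UW$ to the relators gives an admissible presentation. Moreover, any given $g\in H\setminus\{1\}$ can be kept non-trivial.
\end{lem}

\begin{proof}
The coset $\mathcal C$ contains an element $W=a^{m_1}b^{m_2}\cdots a^{m_{2l-1}}b^{m_{2l}}$ with $l\ge200$ and $m_i\in\ZZ$. Changing the exponents by multiples of the index keeps $W$ in $\mathcal C$. So, for any large $M$, we can assume that the $m_i$ lie in $[M,2M]$ and pairwise differ by more than $6$. We take $M-3$ larger than the lengths of the old relators and of a shortest word representing $g$.

The cyclic reduction $R$ of $UW$ consists of $2l$ long positive syllables of distinct lengths between $M-3$ and $2M+3$, and at most three further letters. Hence it satisfies the conditions on individual relators. Among the four inner syllables of any six-syllable subword of $R$, there is a whole long syllable. Such a subword occurs only once in $R$, and does not occur in $R^{-1}$ or in the old relators and their inverses. So it is not a piece. Finally, a shortest word for $g$ does not contain more than half of any relator, old or new, and Greendlinger's lemma applies.
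\end{proof}

\begin{lem}\label{RF}
For every countable group $Q$, there is a residually finite group $\Gamma$ satisfying ($\ast$) with $Out(\Gamma)\cong Q$.
\end{lem}

\begin{proof}
Take letters $t_q$ for $q\in Q$, and put $\theta(t_q)=q$ and $\theta(a)=\theta(b)=1$. A \emph{stage} is a pair $(H,\pi)$ of the following kind. The group $H$ is given by an admissible presentation on $a$, $b$, and finitely many letters $t_q$, all of whose relators are killed by $\theta$. The map $\pi$ is a homomorphism from $H$ to a finite group such that $\pi(F)=\pi(H)$. A stage $(H',\pi')$ \emph{extends} $(H,\pi)$ if its presentation contains that of $H$ and $\Ker(\pi'|_F)\le\Ker(\pi|_F)$. We show that each of the following can be achieved by extending a given stage.

\smallskip
(A) \emph{A given letter $t_q$ is a generator.} If it is missing, add it and put $\pi(t_q)=1$.

\smallskip
(B) \emph{For a given word $U$ of length at most $3$ with $\theta(U)=1$, there is a relator $UW$ with $W\in F$.} Add the letters of $U$ by (A). Then apply Lemma \ref{add} to the coset $\{W\in F\mid\pi(UW)=1\}$, which is non-empty since $\pi(F)=\pi(H)$.

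\smallskip
(C) \emph{A given $f\in F$ is trivial in $H$ or satisfies $\pi(f)\ne1$.} Suppose that $f\ne1$ in $H$. Using Lemma \ref{add}, form an auxiliary quotient $H'$ of $H$ by adding, for each generator $t_q$, a relator $t_qW_q$ with $W_q\in F$ and $\pi(t_qW_q)=1$, keeping $f$ non-trivial. By Theorem \ref{SC} (a), $f$ survives under a homomorphism $\chi$ from $H'$ to a finite group. We keep the presentation of $H$ and replace $\pi$ with $(\pi,\chi)$. This map factors through $H'$, which is generated by $a$ and $b$, so we obtain a stage.

\smallskip
(D) \emph{A given endomorphism $\phi$ of $F$ satisfies one of the following conditions.}
\begin{enumerate}
\item[(D$_1$)] \emph{There is $h\in H$ such that $\phi(f)=hfh^{-1}$ in $H$ for all $f\in F$.}
\item[(D$_2$)] \emph{For some $f\in F$, one of the elements $f,\phi(f)$ is trivial in $H$ and the other has non-trivial image under $\pi$.}
\end{enumerate}
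If, for some $f$, exactly one of $f,\phi(f)$ is trivial in $H$, then (C) gives (D$_2$).

Suppose next that, for some $f$, these two elements are non-trivial and non-commensurable in $H$. Let $e=|\pi(H)|$. By Theorem \ref{SC} (b), there is a homomorphism $\psi$ from $H$ to a finite group under which they have orders $K$ and $2Ke$, respectively. The element $f^{Ke}$ is killed by $\pi$ and $\psi$, but not by $\psi\phi$. Use Lemma \ref{add} with empty $U$ to add a relator $W\in F$ having the same image as $f^{Ke}$ under $(\pi,\psi,\psi\phi)$. Both $\pi$ and $\psi$ descend to the new group, in which $W=1$ and $\phi(W)\ne1$. We are back in the previous case.

In the remaining case, $\phi$ induces an endomorphism of the image of $F$ in $H$ that sends every non-trivial element to a commensurable one. Theorem \ref{SC} (c) gives (D$_1$).

\smallskip
There are countably many requirements (A)--(D), and each remains satisfied under extensions. Starting with $H=F$ and trivial $\pi$, we build a sequence of stages meeting all of them. Let $\widehat\Gamma$ be the direct limit of the groups $H$, and let $\Gamma$ be the image of $F$ in it. By (B) for the words $t_q^{\pm1}at_q^{\mp1}$, $t_q^{\pm1}bt_q^{\mp1}$, and $t_pt_qt_{pq}^{-1}$, the subgroup $\Gamma$ is normal and $\theta$ induces an isomorphism $\widehat\Gamma/\Gamma\cong Q$.

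An element of $F$ that is trivial in $\Gamma$ is trivial at some stage, and is therefore killed by the maps $\pi$ of all stages. So all these maps induce finite quotients of $\Gamma$, and $\Gamma$ is residually finite by (C).

The following properties pass from the groups $H$ to their direct limit: there is no torsion, any two commuting elements generate a cyclic subgroup, $[a,b]\ne1$, and only the identity commutes with both $a$ and $b$. Hence $\rk(\Gamma)=1$ and $\Gamma$ has trivial centralizer in $\widehat\Gamma$. If $\Gamma$ were a non-trivial free product, it would be free of rank $2$ by Grushko's theorem, and $a,b$ would be a basis. This contradicts (B) for the empty word. Thus $\Gamma$ satisfies ($\ast$).

Every automorphism of $\Gamma$ lifts to an endomorphism of $F$. This lift cannot satisfy (D$_2$), so it satisfies (D$_1$). Therefore, $Aut(\Gamma)\cong\widehat\Gamma$ and $Out(\Gamma)\cong Q$.
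\end{proof}

For the finitely presented case, we first express $Q$ as a normalizer quotient.

\begin{lem}\label{NQ}
For every recursively presented group $Q$, there are a finitely presented group $J$ and a non-trivial finitely generated subgroup $C\le J$ such that $N_J(C)/C\cong Q$.
\end{lem}

\begin{proof}
By the Higman--Neumann--Neumann and Higman embedding theorems \cite[Chapter IV]{LS}, $Q$ embeds in a finitely presented group $J_0$ as the subgroup generated by a recursively enumerable set of words. The HNN-extension $J_1=\langle J_0,t\mid[t,Q]=1\rangle$ is finitely generated and recursively presented, so it embeds in a finitely presented group $J_2$. Let
$$J=J_2\ast_{J_0}(J_0\times\langle z\mid z^2\rangle)\qquad{\rm and}\qquad C=\langle t,z\rangle.$$
Since $\langle t\rangle\cap J_0=\{1\}$, normal forms in $J$ show that $C=\langle t\rangle\ast\langle z\rangle$ and $C\cap J_2=\langle t\rangle$. They also show that $C_J(z)=J_0\times\langle z\rangle$.

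All involutions of $C$ are conjugate in $C$, so $N_J(C)\subseteq CJ_0$. If $g\in J_0$ normalizes $C$, then $gtg^{-1}\in\langle t\rangle$. Counting the exponent sum of $t$ in $J_1$ gives $gtg^{-1}=t$, and then $g\in Q$ by Britton's lemma. Conversely, $Q$ centralizes $C$ and meets it trivially. Hence $N_J(C)=C\times Q$.
\end{proof}

Normalizer quotients of edge groups were turned into outer automorphism groups by Logan \cite{Log1,Log2}. We combine this idea with the device of attaching rigid groups along free subgroups (compare \cite{BS}).

\begin{lem}\label{FP}
For every recursively presented group $Q$, there is a finitely presented group $\Gamma$ satisfying ($\ast$) with $Out(\Gamma)\cong Q$.
\end{lem}

\begin{proof}
Let $C\le J$ be as in Lemma \ref{NQ}. Take a finite presentation of $J$ with relators of length at most $3$ and add two free generators $u,v$. This gives a presentation $\langle X\mid\mathcal U\rangle$ of $J\ast F(u,v)$. Apply Lemma \ref{add} successively to all $U\in\mathcal U$ and to all words $x^{\pm1}ax^{\mp1}$ and $x^{\pm1}bx^{\mp1}$ with $x\in X$. We obtain a group $H$ with an admissible presentation and an epimorphism $H\to J\ast F(u,v)$ with kernel $\langle a,b\rangle$.

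The preimage $K$ of $C$ is finitely generated, $C_H(K)=\{1\}$, and $N_H(K)/K\cong Q$. No conjugate of $u$ lies in $K$. For every generator $h\ne u,v$ of $H$, the subgroup $\langle u,v,h\rangle$ is free of rank $3$ by Greendlinger's lemma, since a word in $u,v,h$ does not involve both $a$ and $b$.

Let $H_1,H_2$ be copies of $H$. For $i=1,2$ and each $h$ as above, use Theorem \ref{A} to choose a torsion-free hyperbolic Kazhdan group $\Lambda_{i,h}$ with $Out(\Lambda_{i,h})=\{1\}$. We choose them with pairwise distinct cohomological dimensions, all greater than $2$. Each contains a malnormal free subgroup of rank $3$ (see \cite[Theorem 2.24 and Proposition 4.33]{DGO}). Let $\Gamma_i$ be obtained from $H_i$ by amalgamating, for every $h$, this subgroup of $\Lambda_{i,h}$ with $\langle u,v,h\rangle\le H_i$. Put
$$\Gamma=\Gamma_1\ast_K\Gamma_2.$$
Thus $\Gamma$ is the fundamental group of a finite tree of groups with vertex groups $H_i$ and $\Lambda_{i,h}$. Let $\mathcal T$ be the corresponding Bass--Serre tree. The group $\Gamma$ is finitely presented and has finite cohomological dimension. In particular, it is torsion-free and $\rk(\Gamma)<\infty$.

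For fixed $i$, the groups $\Lambda_{i,h}$ generate $\Gamma_i$, and all of them contain $V_i=\langle u,v\rangle\le H_i$. In any action of $\Gamma$ on a tree with trivial edge stabilizers, they are elliptic by property (T), and hence fix a common vertex. Since $K\ne\{1\}$, the groups $\Gamma_1$ and $\Gamma_2$ fix the same vertex. So $\Gamma$ is freely indecomposable.

By malnormality, a non-trivial element fixes at most one edge at any vertex of $\mathcal T$ of type $\Lambda_{i,h}$. This implies that $H_i$ is malnormal in $\Gamma_i$. Moreover, $V_i$ fixes no edge of type $K$ at the vertex stabilized by $H_i$, so this is the only vertex of type $H_1$ or $H_2$ fixed by $V_i$. Hence
\begin{equation}\label{cent}
C_\Gamma(V_i)=C_{H_i}(V_i)=\{1\}.
\end{equation}
In particular, $\Gamma$ has trivial center and satisfies ($\ast$).

Every $g\in N_H(K)$ defines an automorphism $\phi_g$ of $\Gamma$ that acts on $\Gamma_i$ as conjugation by the copy of $g$ in $H_i$. By (\ref{cent}), $\phi_g$ is inner if and only if the two copies are equal in $\Gamma$, that is, $g\in K$. We obtain an embedding $N_H(K)/K\to Out(\Gamma)$. It remains to show that it is onto.

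Let $\phi\in Aut(\Gamma)$ and $\Lambda=\Lambda_{i,h}$. The Kazhdan group $\phi(\Lambda)$ lies in a vertex stabilizer $S$ of $\mathcal T$. Since $\cd(H)\le2$, the group $S$ is a conjugate of some $\Lambda_{j,h'}$. The Kazhdan group $\phi^{-1}(S)$ contains $\Lambda$ and fixes a vertex. As $\Lambda$ fixes only its own vertex, $\phi(\Lambda)=S$. Comparing dimensions, we see that $S$ is a conjugate of $\Lambda$. Since $Out(\Lambda)=\{1\}$, the restriction $\phi|_\Lambda$ is conjugation by an element of $\Gamma$. By (\ref{cent}), this element depends only on $i$. Thus $\phi$ acts on $\Gamma_i$ as conjugation by some $g_i\in\Gamma$.

By Lemma \ref{Lev}, after composing $\phi$ with an inner automorphism, we have $\phi(\Gamma_i)=\Gamma_i$ and hence $g_i\in\Gamma_i$ for $i=1,2$. Then $\phi(K)=K$, so $g_i\in N_{H_i}(K)$ by malnormality of $H_i$ in $\Gamma_i$. The elements $g_1,g_2$ induce the same automorphism of $K$, and $C_H(K)=\{1\}$. So they are copies of a single element $g\in N_H(K)$, and $\phi=\phi_g$.
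\end{proof}

\subsection{Proofs of Theorems \ref{B} and \ref{C}}

\begin{proof}[Proof of Theorem \ref{B}]
Apply Theorem \ref{main} to the group provided by Lemma \ref{RF}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Lemma \ref{FP} and Theorem \ref{main} show that (a) implies (b), and (b) trivially implies (c).

Suppose that $G$ is finitely presented. Equality of words in $G$ is recursively enumerable. Hence we can list all pairs of tuples of words that define mutually inverse endomorphisms of $G$. This yields a list $\alpha_1,\alpha_2,\ldots$ of all automorphisms, each given together with its inverse. A word in the $\alpha_i^{\pm1}$ is trivial in $Out(G)$ if and only if some element of $G$ conjugates each of the finitely many generators to its image. This condition is recursively enumerable, so (c) implies (a).
\end{proof}

\end{document}
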